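\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[fleqn]{amsmath}
\usepackage{amsthm,amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Ut}{\widetilde{\mathcal U}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Spherical varieties, quantum homogeneous spaces,\\ and coideal subalgebras}
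\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our starting point is the paper \cite{KMST} by Karolinsky, Muzykin, Stolin and Tarasov. Let $G$ be a complex simple Lie group, $\g$ its Lie algebra, and $H$ a Cartan subgroup. That paper lists the Poisson homogeneous structures on $G/U$ for connected reductive $U\supset H$. It then uses Verma modules to build quantum analogues of $G/H$, that is, $U_q\g$-module algebras in which each simple module occurs as often as in $\C[G/H]$. On the Poisson side there is a complete classification of homogeneous spaces \cite{Dr,Ka}. Its quantum counterpart would be a list of \emph{all} module algebras with prescribed multiplicities, for a numerical value of $q$ and with no classical limit assumed. For the two-sphere such a list goes back to Podle\'s \cite{Po}. For semisimple coadjoint orbits in type $A$ it was obtained by Hoshino \cite{Ho}, in the language of semisimple module categories.

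We solve this problem, for every connected reductive $G$, in the multiplicity free case. A $U_q\g$-module algebra without zero divisors which is a sum of pairwise non-isomorphic finite dimensional simple modules will be called a \emph{quantum spherical variety}. The commutative prototypes are the affine spherical varieties, among them the symmetric spaces; their classification is the subject of Luna's program \cite{Lu,Lo,BP}.

The solution has two parts. First, we show that every quantum spherical variety, once its product is twisted by a bicharacter, consists of functions on a quantum group that are annihilated by elements of the form
\[
f_i-c_iK_i^-x_{\tau(i)}-s_i(1-K_i^-),
\]
one for each simple root (Theorem \ref{structure}). Here $f_i$ is a Chevalley generator, $K_i^-$ is grouplike, $x_j$ is a root vector, $\tau$ is a partially defined map on the Dynkin diagram, and $c_i,s_i$ are numbers. Secondly, we find exactly which parameters occur, and we compute the corresponding highest weights. The outcome is Theorem \ref{main}: each quantum spherical variety lies in a unique maximal one with the same weight lattice, and the maximal ones are in bijection with explicit data. The equations on $c_i,s_i$ involve only two nodes of the diagram at a time. As applications we prove that quantum symmetric spaces are rigid at every $q$ that is not a root of unity (Theorem \ref{symmetric}), and that the spheres $Spin(7)/G_2$ and $Spin(9)/Spin(7)$ have no quantum analogues (Corollary \ref{nogo}).

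Elements of the above shape were introduced by Letzter \cite{L1,L2} as generators of quantum symmetric pairs (see also \cite{Ko}). She also characterized her coideal subalgebras as the maximal ones with the given specialization at $q=1$. Uniqueness of the quantization of symmetric spaces over formal power series is studied in \cite{DNTY}. Some of our equations are known for special data. Condition (a) of Definition \ref{admissible} defines the generalized Satake diagrams of \cite{RV}. Equations on the $s_i$ appear for generalized $q$-Onsager algebras in \cite{BB}. Multiparameter versions with an involutive $\tau$, and the reduction of their defining relations to scalar conditions, are in \cite{KY}. In all these works either the form of the generators or a classical limit is part of the hypotheses; here both are absent. Our main tool is a quantum version of the local structure theorem of \cite{BLV}. It is stronger than the classical one, because conjugation by highest weight vectors singles out a canonical slice.

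We do not treat algebras with higher multiplicities, such as $\C[G/H]$ in rank greater than one. Also, we show that a non-maximal algebra is determined by its datum and its weight monoid, but we do not list the submonoids that occur.

The paper is organized as follows. In Section \ref{prelim} we fix notation and find the skew primitive elements of a certain coalgebra. In Section \ref{construction} we attach an algebra to each spherical datum. Section \ref{local} goes in the opposite direction. In Section \ref{classification} we analyze the Serre relations and prove the classification theorem. Section \ref{examples} contains examples and applications.

Throughout, the ground field is $\C$ and $q\in\C^*$ is not a root of unity. Rational powers of $q$ are defined by a fixed logarithm.

\section{Twisted quantum groups}\label{prelim}

\subsection{Definitions}

Let $G$ be a connected reductive group with maximal torus $H$, character lattice $P$, dominant weights $P_+$, and simple roots $\alpha_i$, $i\in I$. Put $Q_+=\sum\Z_+\alpha_i$, and let $\hgt$ be the height. Fix a Weyl group invariant scalar product, rational on $P$, for which the numbers $d_i=(\alpha_i,\alpha_i)/2$ are integers. We write $\lambda_i=(\alpha_i,\lambda)/d_i$, $a_{ij}=(\alpha_i,\alpha_j)/d_i$, $q_i=q^{d_i}$, and $[k]_i=(q_i^k-q_i^{-k})/(q_i-q_i^{-1})$.

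The Hopf algebra $U_q\g$ is generated by $E_i$, $F_i$ and the group $H=\Hom(P,\C^*)$, with the relations and coproduct of \cite{Ja}. Modules are graded by $P$, and $t\in H$ acts on the weight space $V[\mu]$ by $t(\mu)$. Let $V(\lambda)$ be the simple module with highest weight $\lambda\in P_+$ and highest weight vector $v_\lambda$. We use the following standard facts \cite{Ja,Jo}. Finite dimensional modules are completely reducible. The module $V(\lambda)$ is the quotient of the Verma module by the vectors $F_i^{\lambda_i+1}v_\lambda$. The graded dual of the positive part of $U_q\g$ is generated by its elements of degrees $\alpha_i$. The algebra $\C[G]_q$ of matrix elements has no zero divisors.

\begin{definition}
A \emph{quantum spherical variety} is a unital $U_q\g$-module algebra $A$ without zero divisors such that $A\cong\bigoplus_{\lambda\in\Gamma}V(\lambda)$ as a module, for some subset $\Gamma\subset P_+$.
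\end{definition}

Let $a_\lambda\in A$ be a highest weight vector of weight $\lambda\in\Gamma$. Then $a_\lambda a_\mu$ is a nonzero multiple of $a_{\lambda+\mu}$. So $\Gamma$ is a monoid, the \emph{weight monoid} of $A$. The group $\Xi$ generated by $\Gamma$ is the \emph{lattice} of $A$. The formula
\[
a_\mu a_\lambda=\omega(\lambda,\mu)\,a_\lambda a_\mu
\]
defines an alternating bicharacter $\omega$ of $\Xi$. We call $A$ \emph{maximal} if it is not a proper module subalgebra of a quantum spherical variety with the same lattice.

\subsection{Twisting}

Let $\Xi\subset P$ be any subgroup generated by its dominant elements, and let $\omega$ be an alternating bicharacter of $\Xi$. Put
\[
X=\{k\in I\mid(\alpha_k,\Xi)=0\},\qquad \gamma_j=w_X\alpha_j\quad(j\notin X),
\]
where $w_X$ is the longest element of the Weyl group of $X$. The lattice $\Xi$ embeds in the torsion free quotient of $P/\sum_{k\in X}\Z\alpha_k$, and $\C^*$ is divisible. Hence there is a bicharacter $\psi$ of $P$, trivial when one argument is $\alpha_k$ with $k\in X$, such that $\omega(\lambda,\mu)=\psi(\lambda,\mu)/\psi(\mu,\lambda)$ on $\Xi$. We fix one such $\psi$ for each pair $(\Xi,\omega)$, taking $\psi=1$ if $\omega=1$, and extend $\omega$ to $P$ by the same formula.

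Define $K^\pm_\beta\in H$ by $K_\beta^\pm(\mu)=q^{\pm(\beta,\mu)}\omega(\beta,\mu)$, and set $K_i^\pm=K^\pm_{\alpha_i}$. Evaluating at $\delta$ and at $\beta+\gamma$ respectively, we get two facts that will be used repeatedly:
\begin{gather}
\text{if }0\ne\delta\in\Xi,\text{ then }K_\delta^+\text{ and }K^-_\delta\text{ are nontrivial on }\Xi;\label{nontriv}\\
\text{if }\beta+\gamma\in\Xi\text{ and }K_\beta^-K_\gamma^+=1\text{ on }\Xi,\text{ then }(\beta,\beta)=(\gamma,\gamma).\label{length}
\end{gather}

Let $\U$ be the algebra $U_q\g$ with the coproduct conjugated by $\psi$, that is, replaced by $\psi^{-1}\Delta(\cdot)\psi$. From now on $\Delta$ denotes the new coproduct. The elements $e_i=E_i\,\psi(\alpha_i,\cdot)$ and $f_i=(q_i-q_i^{-1})\psi(\cdot,\alpha_i)^{-1}F_i$ satisfy
\[
\Delta e_i=e_i\otimes1+K_i^+\otimes e_i,\quad
\Delta f_i=f_i\otimes K_i^-+1\otimes f_i,\quad
[e_i,f_j]=\delta_{ij}(K_i^+-K_i^-).
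\]
Multiplying the product of vectors of weights $\lambda,\mu$ by $\psi(\lambda,\mu)$ turns a $U_q\g$-module algebra $A$ into a $\U$-module algebra $A^\psi$. This operation is invertible.

For $i\ne j$ put $\chi_{ij}=K_j^+(\alpha_i)=q^{(\alpha_i,\alpha_j)}\omega(\alpha_j,\alpha_i)$. The Serre relation for the $f$'s reads $S_{ij}=0$, where
\[
S_{ij}=y_{1-a_{ij}},\qquad y_0=f_j,\qquad y_{n+1}=f_iy_n-\chi_{ij}q_i^{2n}y_nf_i .
\]
Let $\U^+$ be generated by the $e_i$, and $\U^{\geq0}$ by $\U^+$ and $H$. Let $\Ut$ be the Hopf algebra obtained from $\U$ by dropping the relations $S_{ij}=0$. It is the tensor product of the free algebra on the $f_i$ and $\U^{\geq0}$. In $\Ut$ the element $S_{ij}$ commutes with all $e_l$, and
\[
\Delta S_{ij}=S_{ij}\otimes K^-_{\beta_{ij}}+1\otimes S_{ij},\qquad\beta_{ij}=(1-a_{ij})\alpha_i+\alpha_j .
\]
These are the twisted forms of the formulas in \cite[Chapter 4]{Ja}.

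\subsection{The coalgebra of the open cell}

Put $N=\U^+/\sum_{k\in X}e_k\U^+$. This is a right $\U^+$-module graded by $Q_+$. The \emph{level} of $\beta\in Q_+$ is the sum of its coefficients outside $X$. For dominant $\lambda\in\Xi$ consider the pairing
\begin{equation}\label{pairing}
N_\beta\times V(\lambda)[\lambda-\beta]\to\C v_\lambda,\qquad(u,v)\mapsto uv .
\end{equation}
By the presentation of the dual module, it has no kernel on the right, and it is perfect if $\lambda_i\geq\hgt\beta$ for all $i\notin X$.

For $u\in\U^+$ write $\Delta u=\sum u'K^+_{\deg u''}\otimes u''$. The graded dual $R$ of $\U^+$ has the product $(\xi\eta)(u)=\sum\xi(u')\eta(u'')$. The following lemma is known (cf.\ \cite{Gr}); we include the short proof.

\begin{lemma}\label{levelone}
$(1)$ The elements of $N$ of level one killed by all $e_k$, $k\in X$, have a basis $x_j$, $j\notin X$, with $\deg x_j=\gamma_j$.

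$(2)$ The graded dual $N^*\subset R$ is a subalgebra generated by its elements of level one.
\end{lemma}

\begin{proof}
(1) Let $\U_X^+$ be generated by the $e_k$, $k\in X$. By the Serre relations, the image of $e_j\U_X^+$ in $N$ is isomorphic to $\U_X^+/\sum_ke_k^{1-a_{kj}}\U_X^+$. This is a simple right module over the Levi subalgebra of $X$, and its two extreme vectors have degrees $\alpha_j$ and $w_X\alpha_j$.

(2) The operators $(\partial_k\xi)(u)=\xi(e_ku)$ satisfy $\partial_k(\xi\eta)=(\partial_k\xi)\eta+K_k^+(\deg\xi)\,\xi\,\partial_k\eta$. Their common kernel for $k\in X$ is $N^*$, which is therefore a subalgebra. Let $R'$ be generated by the level one part of $N^*$. Let $\xi_i\in R$ be dual to $e_i$, and let $R_X$ be generated by the $\xi_k$, $k\in X$. If $y\in N^*$ is homogeneous of level one and $k\in X$, then $y\xi_k-K_k^+(\deg y)\xi_ky$ again lies in $N^*$. Since $\xi_j\in R'$ for $j\notin X$, it follows that $R=R'R_X$.

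Write an element of $N^*$ as $\sum y_az_a$, where $z_a\in R_X$ and the $y_a\in R'$ are homogeneous and linearly independent. Suppose the largest height occurring in the $z_a$ is $n>0$. Applying all products of $n$ operators $\partial_k$, we find that the components of height $n$ vanish. Thus all $z_a$ are scalars.
\end{proof}

We fix homogeneous representatives $x_j\in\U^+$, with $x_j=e_j$ if $\gamma_j=\alpha_j$.

Let $H_0\subset H$ be the annihilator of $\Xi$. The elements $e_k$ ($k\in X$) and $t-1$ ($t\in H_0$) generate a right ideal $\J_0$ of $\U^{\geq0}$, which is also a coideal. Put
\[
D=\U^{\geq0}/\J_0=\C[\Hom(\Xi,\C^*)]\otimes N .
\]
This is a $Q_+$-graded coalgebra and a right $\U^{\geq0}$-module.

\begin{proposition}\label{primitive}
Let $\beta\in Q_+$ and $\kappa=K_\beta^-$. Suppose that $z\in D$ has all its degrees in $\Xi-\beta$, that $\Delta z=z\otimes\kappa+1\otimes z$, and that $ze_k=0$ for $k\in X$. Then
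\[
z=s(1-\kappa)+c\,\kappa x_j .
\]
Here $s=0$ unless $\beta\in\Xi$, and $c=0$ unless $\beta+\gamma_j\in\Xi$ and $\kappa K^+_{\gamma_j}=1$ on $\Xi$.
\end{proposition}

\begin{proof}
The component of degree zero is skew primitive in a group algebra, so it is a multiple of $1-\kappa$. Let $\sum_ttu_t$ be a nonzero component of degree $\gamma\ne0$. The part of $\Delta z$ of bidegree $(\gamma,0)$ shows that only $t=\kappa$ occurs. The part of bidegree $(0,\gamma)$ gives $\kappa K_\gamma^+=1$ on $\Xi$. By \eqref{nontriv}, at most one $\gamma\in\Xi-\beta$ has this property. The remaining parts of $\Delta z$ vanish, so $u_\kappa$ is orthogonal to all products of two elements of $N^*$ of positive degree. Now apply Lemma \ref{levelone}.
\end{proof}

\section{From spherical data to module algebras}\label{construction}

For $i,j\notin X$ we say that $i$ is \emph{linked} to $j$ if $\sigma=\alpha_i+\gamma_j$ lies in $\Xi$ and $K_i^-K^+_{\gamma_j}=1$ on $\Xi$. The second condition means that
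\begin{equation}\label{link}
\omega(\sigma,\lambda)=q^{(\alpha_i-\alpha_j,\lambda)}\quad\text{for all }\lambda\in\Xi .
\end{equation}
The case $i=j$ is allowed. By \eqref{nontriv}, each of $i,j$ determines the other. We write $j=\tau(i)$ and $\sigma=\sigma_i$. By \eqref{length}, $d_{\tau(i)}=d_i$.

\begin{definition}
A \emph{spherical datum} is a quadruple $\dd=(\Xi,\omega,c,s)$, where $\Xi$ and $\omega$ are as above and $c,s\in\C^I$. We require that $c_i=0$ unless $\tau(i)$ is defined, and $s_i=0$ unless $\alpha_i\in\Xi$. Two data are \emph{equivalent} if they differ by a substitution $(c_i,s_i)\mapsto(t(\sigma_i)c_i,\,t(\alpha_i)s_i)$ with $t\in H$.
\end{definition}

Let $\Sigma$ be the set of all $\sigma_i$ with $c_i\ne0$ and all $\alpha_i$ with $s_i\ne0$. Put
\[
b_i=f_i-c_iK_i^-x_{\tau(i)}-s_i(1-K_i^-),\qquad i\in I .
\]
In particular $b_k=f_k$ for $k\in X$. Let $\J$ be the right ideal of $\Ut$ generated by $\J_0$ and the $b_i$. Since $x_j$ has level one, $\Delta x_j\equiv x_j\otimes1+K^+_{\gamma_j}\otimes x_j$ in $D\otimes D$. By the definition of $\tau$ it follows that
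\[
\Delta b_i\equiv b_i\otimes K_i^-+1\otimes b_i\pmod{\J_0\otimes\U^{\geq0}+\U^{\geq0}\otimes\J_0}.
\]
Hence $\J$ is a coideal.

A linear functional $\varphi$ on a $\Ut$-module $V$ is called \emph{spherical} if $\varphi(\J V)=0$. This means that $\varphi$ vanishes on $V[\mu]$ for $\mu\notin\Xi$, that $\varphi e_k=0$ for $k\in X$, and that
\begin{equation}\label{recursion}
\varphi(f_iv)=c_i\,\varphi(K_i^-x_{\tau(i)}v)+s_i\,\varphi\bigl((1-K_i^-)v\bigr)\qquad(i\in I,\ v\in V).
\end{equation}
Suppose $V$ is generated by a highest weight vector of weight $\lambda$. Induction on height in \eqref{recursion} shows that $\varphi$ is determined by its value on that vector, and that $\varphi$ is supported on the weights in $\lambda-\Z_+\Sigma$.

Let $\Gamma(\dd)$ be the set of $\lambda\in P_+$ for which $V(\lambda)$ has a nonzero spherical functional. Let $\OO(\dd)$ be the span of the functions $u\mapsto\varphi(uv)$ on $\U$, where $\varphi$ is a spherical functional on a finite dimensional module $V$ and $v\in V$. We equip it with the regular action $(uf)(u')=f(u'u)$.

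\begin{proposition}\label{algebra}
The space $\OO(\dd)$ is a $\U$-module algebra, with the product dual to $\Delta$. After the twist by $\psi$ is undone, it becomes a quantum spherical variety. Its weight monoid is $\Gamma(\dd)\subset\Xi$, its bicharacter is the restriction of $\omega$, and
\begin{equation}\label{tails}
V(\lambda)\cdot V(\mu)\subset\bigoplus_{\nu\in\lambda+\mu-\Z_+\Sigma}V(\nu).
\end{equation}
Equivalent data give isomorphic algebras.
\end{proposition}

\begin{proof}
Since $\J$ is a coideal, a tensor product of spherical functionals is spherical. So $\OO(\dd)$ is an algebra. It is multiplicity free by the uniqueness of spherical functionals, and \eqref{tails} follows from the description of their supports. It has no zero divisors, because it lies in a twist of $\C[G]_q$ by a bicharacter of the $P\times P$-grading.

Normalize the spherical functional $\varphi$ on $V(\lambda)$ by $\varphi(v_\lambda)=1$. The corresponding highest weight vectors satisfy $a_\lambda a_\mu=a_{\lambda+\mu}$ for the product dual to $\Delta$. Hence the bicharacter of the untwisted algebra is $\omega$. Finally, for $t\in H$ the map $f\mapsto f(t^{-1}\,\cdot\,)$ is an isomorphism of $\OO(\dd)$ onto the algebra of the transformed datum.
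\end{proof}

We use the notation $\OO(\dd)$ for the untwisted algebra as well.

\section{From module algebras to spherical data}\label{local}

Let $A$ be a quantum spherical variety with weight monoid $\Gamma$, lattice $\Xi$ and bicharacter $\omega$. In this section we replace $A$ by $A^\psi$. Then the $a_\lambda$ commute. A commutative twisted group algebra of a lattice is untwisted, so we may assume that $a_\lambda a_\mu=a_{\lambda+\mu}$.

\begin{lemma}\label{cell}
The $a_\lambda$ form an Ore set. The localization $\B$ is a $\U^{\geq0}$-module algebra with an algebra grading $\B=\bigoplus_{\beta\in Q_+,\,\nu\in\Xi}\B(\beta,\nu)$ having the following properties.

$(1)$ Every $x\in\B(\beta,\nu)$ has weight $\nu-\beta$, and $a_\lambda xa_\lambda^{-1}=K_\beta^+(\lambda)\,x$ for $\lambda\in\Xi$.

$(2)$ We have $\B(0,\nu)=\C a_\nu$ and $e_j\B(\beta,\nu)\subset\B(\beta-\alpha_j,\nu)$. The action defines a perfect pairing $N_\beta\times\B(\beta,\nu)\to\C a_\nu$.
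\end{lemma}

\begin{proof}
For $\mu\in P$ and $n\geq0$, let $A_{\mu,n}$ be the sum of the spaces $V(\lambda)[\mu]\subset A$ with $\hgt(\lambda-\mu)\leq n$. It consists of the elements of weight $\mu$ killed by all $\U^+_\beta$ with $\hgt\beta>n$. If $x\in A_{\mu,n}$, $u\in\U_\beta^+$ and $\hgt\beta=n$, then $ux$ is a multiple of $a_{\mu+\beta}$, and is zero if $\mu+\beta\notin\Gamma$. By \eqref{pairing} we obtain an embedding
\begin{equation}\label{symbol}
A_{\mu,n}/A_{\mu,n-1}\hookrightarrow\bigoplus_{\beta\in\Xi-\mu,\ \hgt\beta=n}N_\beta^* .
\end{equation}
Given $\mu$ and $n$, choose $\nu\in\Gamma$ such that $\mu+\beta+\nu\in\Gamma$ and $(\mu+\beta+\nu)_i\geq n$ for all $i\notin X$ and all $\beta\in(\Xi-\mu)\cap Q_+$ of height at most $n$. Then \eqref{symbol} is bijective for all weights in $\mu+\nu+\Gamma$ and all heights up to $n$.

Since the $e_j$ kill $a_\lambda$, for $u\in\U_\beta^+$ we have
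\begin{equation}\label{leftright}
u(xa_\lambda)=(ux)a_\lambda,\qquad u(a_\lambda x)=K_\beta^+(\lambda)\,a_\lambda(ux).
\end{equation}
Thus right and left multiplication by $a_\lambda$ preserve the filtration, and they act on the summand $N_\beta^*$ of \eqref{symbol} by $1$ and $K_\beta^+(\lambda)$ respectively. In particular, both are bijections $A_{\mu+\nu,n}\to A_{\mu+\nu+\lambda,n}$. For $x\in A_{\mu,n}$ this gives $xa_\nu a_\lambda\in a_\lambda A$ and $a_\lambda a_\nu x\in Aa_\lambda$, which are the Ore conditions. The action of $\U^{\geq0}$ extends to $\B$, and \eqref{leftright} remains valid there.

Each weight space $\B[\mu]$ is a union of finite dimensional spaces $\B_{\mu,n}$, for which \eqref{symbol} is bijective. The conjugations by the $a_\lambda$ commute, and they act on the summand $N_\beta^*$ by the character $K^+_\beta|_\Xi$. By \eqref{nontriv}, these characters are distinct for distinct $\beta\in\Xi-\mu$. Therefore $\B[\mu]$ is the direct sum of the joint eigenspaces, and the eigenspace of $K_\beta^+$ maps isomorphically onto $N_\beta^*$. Call this eigenspace $\B(\beta,\mu+\beta)$. Weights and eigenvalues are multiplicative, so this is an algebra grading. By \eqref{leftright}, $e_j$ divides the eigenvalue by $K_j^+$. This proves (2).
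\end{proof}

\begin{theorem}\label{structure}
There is a spherical datum $\dd=(\Xi,\omega,c,s)$ such that $A$ embeds in $\OO(\dd)$ as a module algebra. This datum is unique up to equivalence.
\end{theorem}

\begin{proof}
Define $\eps:\B\to\C$ by $\eps(a_\nu)=1$ and $\eps(\B(\beta,\nu))=0$ for $\beta\ne0$. By Lemma \ref{cell}, $\eps$ is an algebra homomorphism and $\eps\J_0=0$. For $t\in H$, $u\in\U^+$ we have
\begin{equation}\label{eval}
\eps\bigl(tu(xa_\nu)\bigr)=t(\nu)\,\eps(tux).
\end{equation}
Together with Lemma \ref{cell}(2) and the linear independence of characters, this shows that the map $z\mapsto\eps z$ from $D$ to $\B^*$ is injective, even after restriction to $A$. Under this map the coproduct of $D$ is dual to the product of $\B$.

Fix $i\in I$ and put $\kappa=K_i^-$. The functional $d=\eps f_i$ on $A$ satisfies
\begin{equation}\label{derivation}
d(xy)=d(x)\,\eps(\kappa y)+\eps(x)\,d(y).
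\end{equation}
So $\eps$, $d$ and $\eps\kappa$ are the entries of a homomorphism into upper triangular $2\times2$ matrices. It is invertible on the $a_\lambda$, hence $d$ extends to $\B$. The extension is supported on the weights in $\alpha_i+\Xi$. We claim that $d\in\eps D$.

If $\alpha_i\notin\Xi$, then $d(a_\lambda)=0$ for all $\lambda$, and we put $s=0$. If $\alpha_i\in\Xi$, then $\kappa$ is nontrivial on $\Xi$. Applying \eqref{derivation} to $a_\lambda a_\mu=a_\mu a_\lambda$, we get $d(a_\lambda)=s(1-\kappa(\lambda))$ for a constant $s$. In both cases $d'=d-s\,\eps(1-\kappa)$ satisfies \eqref{derivation} and kills the $a_\lambda$. Hence
\[
d'(a_\lambda x)=d'(x),\qquad d'(xa_\lambda)=\kappa(\lambda)\,d'(x).
\]
Comparing this with Lemma \ref{cell}(1), we see that $d'$ vanishes on $\B(\beta,\nu)$ unless $\alpha_i+\beta\in\Xi$ and $\kappa K_\beta^+=1$ on $\Xi$. At most one $\beta$ satisfies these conditions. By Lemma \ref{cell}(2) and \eqref{eval}, $d'=\eps\kappa u$ for some $u\in N_\beta$. The claim follows.

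Thus $d=\eps z$, where $z\in D$ has degrees in $\Xi-\alpha_i$. By \eqref{derivation}, $\Delta z=z\otimes\kappa+1\otimes z$. For $k\in X$ we have $K_k^\pm\in H_0$, so
\[
\eps f_ie_k=\eps e_kf_i-\delta_{ik}\,\eps(K_k^+-K_k^-)=0 ,
\]
that is, $ze_k=0$. By Proposition \ref{primitive}, $z=s_i(1-\kappa)+c_i\kappa x_j$.

If $i\notin X$ and $c_i\ne0$, then $i$ is linked to $j$. If $i\in X$, then $s_i=0$. In that case also $c_i=0$: otherwise $\alpha_i+\gamma_j$ would be orthogonal to $\alpha_i$, and \eqref{length} would force $\gamma_j=-\alpha_i$. We have found a datum $\dd$ for which $\eps$ is spherical. The map sending $x\in A$ to the function $u\mapsto\eps(ux)$ is a homomorphism of module algebras $A\to\OO(\dd)$. It is injective, since $\eps(a_\lambda)\ne0$.

Suppose $A$ also embeds in $\OO(\dd')$, where $\dd'=(\Xi,\omega,c',s')$. Evaluation at $1\in\U$ gives a character $\eps'$ of $A$ which is spherical for $\dd'$ and nonzero on the $a_\lambda$. Passing to an equivalent datum, we may assume that $\eps'(a_\lambda)=1$. Extend $\eps'$ to $\B$. It kills $\B(\beta,\nu)$ for $\beta\notin\Xi$, because it is supported on weights in $\Xi$. It kills $\B(\beta,\nu)$ for $0\ne\beta\in\Xi$, by Lemma \ref{cell}(1) and \eqref{nontriv}. So $\eps'=\eps$. The injectivity of $z\mapsto\eps z$ now gives $c'=c$ and $s'=s$.
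\end{proof}

\section{The classification}\label{classification}

For an arbitrary datum $\dd$ the monoid $\Gamma(\dd)$ need not generate $\Xi$. It remains to decide when it does, and to compute it in that case.

\subsection{Serre relations}

Let $\Mt(\lambda)$ be the Verma module over $\Ut$. It has a basis $wv_\lambda$, where $w$ runs over the words in the $f_i$.

\begin{lemma}\label{verma}
For $\lambda\in\Xi$ there is a spherical functional $\varphi_\lambda$ on $\Mt(\lambda)$ with $\varphi_\lambda(v_\lambda)=1$. The natural map $D\to\Ut/\J$ is an isomorphism of coalgebras.
\end{lemma}

\begin{proof}
Since $\Mt(\lambda)=\C v_\lambda\oplus\bigoplus_if_i\Mt(\lambda)$, formula \eqref{recursion} defines $\varphi_\lambda$ recursively, and its support lies in $\Xi$. We prove that $\varphi_\lambda(e_kv)=0$ for $k\in X$, by induction on the height of the word defining $v$. The element $[e_k,f_i]$ is killed by $\varphi_\lambda$, because $K_k^\pm\in H_0$. Therefore
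\[
\varphi_\lambda(e_kf_iv)=c_i\,\varphi_\lambda(K_i^-x_{\tau(i)}e_kv)+s_i\,\varphi_\lambda\bigl((1-K_i^-)e_kv\bigr).
\]
The right hand side vanishes by induction, since $x_{\tau(i)}e_k\in\sum_{l\in X}e_l\U^+$.

Modulo $\J$ we may replace a leftmost factor $f_i$ by $f_i-b_i\in\U^{\geq0}$ and move the latter to the right. Repeating this shows that $D\to\Ut/\J$ is surjective. Suppose $z=\sum t\,u_{\beta,t}\ne0$ lies in the kernel, where $u_{\beta,t}\in N_\beta$. Take $\beta$ of minimal height occurring in $z$. For $v\in\Mt(\lambda)[\lambda-\beta]$ the equality $\varphi_\lambda(zv)=0$ says that $\sum_tt(\lambda)u_{\beta,t}v=0$. By \eqref{pairing}, $\sum_tt(\lambda)u_{\beta,t}=0$ for all $\lambda$ in a translate of $\Xi\cap P_+$. This monoid generates $\Xi$, so all $u_{\beta,t}$ vanish, a contradiction.
\end{proof}

\begin{lemma}\label{serre}
There are numbers $o_{ij}$, equal to zero unless $\beta_{ij}\in\Xi$, such that
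\[
S_{ij}\equiv o_{ij}(1-K^-_{\beta_{ij}})\pmod\J .
\]
If $\Gamma(\dd)$ generates $\Xi$, then all $o_{ij}$ vanish. If all $o_{ij}$ vanish, then $\Gamma(\dd)$ consists of those $\lambda\in\Xi\cap P_+$ for which $\varphi_\lambda(f_i^{\lambda_i+1}v_\lambda)=0$ for all $i$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_{ij}$. The ideal $\J$ is homogeneous for the grading by $P/\Xi$, and $S_{ij}$ commutes with the $e_k$. So Proposition \ref{primitive} applies to the class of $S_{ij}$ in $D$, and this class equals $o_{ij}(1-K_\beta^-)+cK_\beta^-x_l$. Suppose $c\ne0$. The reduction of $S_{ij}$ modulo $\J$ introduces no generators $e_m$ with $m\notin X$ other than $e_{\tau(i)}$ and $e_{\tau(j)}$. Hence $d_l$ is $d_i$ or $d_j$. But \eqref{length} gives $2d_l=(\beta,\beta)=2(1-a_{ij})d_i+2d_j$, which is impossible. Thus $c=0$.

If $\lambda\in\Gamma(\dd)$, then $0=\varphi_\lambda(S_{ij}v_\lambda)=o_{ij}(1-K_\beta^-(\lambda))$. By \eqref{nontriv}, $o_{ij}\ne0$ would confine $\Gamma(\dd)$ to a proper subgroup of $\Xi$.

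Suppose all $o_{ij}$ vanish. Then $\varphi_\lambda$ kills $S_{ij}\Mt(\lambda)$. By \eqref{recursion} and induction on height, it kills the submodule spanned by the vectors $wS_{ij}v$. So it descends to the Verma module over $\U$. There the vectors $f_i^{\lambda_i+1}v_\lambda$ are singular, and $\varphi_\lambda$ kills the submodules they generate if and only if it kills the vectors themselves.
\end{proof}

\subsection{Computations in rank one and two}

For $i,j\in I$ put $c_{ij}=c_i$ if $\tau(i)=j$ and $\gamma_j=\alpha_j$, and $c_{ij}=0$ otherwise. For $\ell\geq0$ define a polynomial in $w$ by
\[
p_{i,\ell}(w)=\bigl(s_i(1-w)\bigr)^{\epsilon}\prod_{\substack{0<k\leq\ell\\ k\equiv\ell\ (2)}}
\Bigl(s_i^2(1-wq_i^k)(1-wq_i^{-k})+c_{ii}(1-q_i^{-2})[k]_i^2\Bigr),
\]
where the first factor is present ($\epsilon=1$) for even $\ell$ and omitted for odd $\ell$.

\begin{lemma}\label{rankone}
Let $\varphi$ be a spherical functional, and let $v$ be a vector of weight $\mu\in\Xi$ with $e_iv=0$ and $\ell=\mu_i\geq0$. Assume that $c_{ii}\ne0$, or that $v$ is killed by all $e_j$. Then
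\[
\varphi(f_i^{\ell+1}v)=p_{i,\ell}(\omega(\alpha_i,\mu))\,\varphi(v).
\]
\end{lemma}

\begin{proof}
Put $w=\omega(\alpha_i,\mu)$, $r_n=\varphi(f_i^nv)$, $s=s_i$, $c=c_{ii}$. If $c=0$, the first term in \eqref{recursion} does not contribute. Then $r_{n+1}=s(1-wq_i^{2n-\ell})r_n$, and the formula follows.

If $c\ne0$, then $w^2=1$ by \eqref{link}. On the vectors $f_i^nv$ the operators $E=we_i$, $f_i$ and $K=wK_i^+$ satisfy $[E,f_i]=K-K^{-1}$, and $K_i^-=wK^{-1}$. Put $Y_y=f_i-cK^{-1}E+yK^{-1}$. By \eqref{recursion}, $\varphi$ kills $(s-Y_{ws})f_i^nv$. This is the three-term recursion for the principal minors of a tridiagonal matrix. It gives $r_{\ell+1}=\det(s-Y_{ws})\,r_0$, where the determinant is taken in the simple $U_{q_i}\mathfrak{sl}_2$-module $V_\ell$ of dimension $\ell+1$.

The eigenvalues of $Y_y$ on $V_\ell$ are known \cite{Kw}. They are $aq_i^k+a'q_i^{-k}$ for $k=\ell,\ell-2,\dots,-\ell$, where
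\[
a+a'=y,\qquad aa'(q_i-q_i^{-1})^2=c(1-q_i^{-2}).
\]
Indeed, this is immediate for $\ell\leq1$. The general case follows by induction from $V_\ell\otimes V_1=V_{\ell+1}\oplus V_{\ell-1}$ and $\Delta Y_y=Y_y\otimes K^{-1}+1\otimes Y_0$. Multiplying the factors with indices $k$ and $-k$ in pairs, we obtain $p_{i,\ell}(w)$.
\end{proof}

\begin{proposition}\label{ranktwo}
$(1)$ If $i$ or $j$ lies in $X$, then $o_{ij}\ne0$ exactly when $j\in X$, $a_{ij}=a_{ji}=-1$, $c_i\ne0$ and $\gamma_{\tau(i)}=\alpha_i+\alpha_j$.

$(2)$ If $i,j\notin X$, then $o_{ij}=s_j\,p_{i,-a_{ij}}(\omega(\alpha_j,\alpha_i))+r_{ij}$, where
\[
r_{ij}=\begin{cases}
c_{ij}-\chi_{ij}c_{ji},&a_{ij}=0,\\
s_i(1-\chi_{ij}q_i^2)\bigl(c_{ij}-\chi_{ij}(1+q_i^2)c_{ji}\bigr),&a_{ij}=-1,\\
0,&a_{ij}\leq-2.
\end{cases}
\]
\end{proposition}

\begin{proof}
Write $\beta=\beta_{ij}$ and $\chi=\chi_{ij}$. We compute $o_{ij}$ from the identity
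\begin{equation}\label{oij}
\varphi_\lambda(S_{ij}v_\lambda)=o_{ij}(1-K_\beta^-(\lambda)),\qquad\lambda\in\Xi .
\end{equation}
Note that $x_l$ kills all words in $f_i,f_j$ applied to $v_\lambda$, unless $\gamma_l$ is a combination of $\alpha_i$ and $\alpha_j$.

(1) If $o_{ij}\ne0$, then $\beta$ is orthogonal to $X$. Since $(\beta,\alpha_i)>0$, we have $i\notin X$ and $j\in X$. The equation $(\beta,\alpha_j)=0$ forces $a_{ij}=a_{ji}=-1$. Assume all this. Then $\alpha_i\notin\Xi$, so $s_i=0$, and
\[
S_{ij}=f_i^2f_j-\chi(1+q_i^2)f_if_jf_i+\chi^2q_i^2f_jf_i^2 .
\]
We have $\varphi_\lambda f_j=0$, and $f_jv_\lambda$ is singular. So only the middle term contributes to \eqref{oij}, and it gives a nonzero multiple of $c_i\varphi_\lambda(K_i^-x_{\tau(i)}f_jf_iv_\lambda)$. This vanishes unless $\gamma_{\tau(i)}=\alpha_i+\alpha_j$. In that case the class of $x_{\tau(i)}$ in $N$ is a nonzero multiple of $e_ie_j$, and $e_ie_jf_jf_iv_\lambda\ne0$ when $\lambda_i\ne0$.

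(2) Let $w$ be a word in $f_i,f_j$, and let $|w|\in Q_+$ be its degree. For $l\in\{i,j\}$, formula \eqref{recursion} becomes
\begin{multline*}
\varphi_\lambda(f_lwv_\lambda)=s_l\bigl(1-K_l^-(\lambda-|w|)\bigr)\varphi_\lambda(wv_\lambda)\\
+\sum_{w=w_1f_mw_2}c_{lm}\Bigl(K_m^+(|w_1|)-K_m^-(|w_1|)\,K^-_{\alpha_l+\alpha_m}(\lambda-|w_1w_2|)\Bigr)\varphi_\lambda(w_1w_2v_\lambda).
\end{multline*}
Here we used that $K_l^-K_m^+=1$ on the support of $\varphi_\lambda$ when $c_{lm}\ne0$. So $\lambda\mapsto\varphi_\lambda(wv_\lambda)$ is a linear combination of the characters $K_\delta^-$ with $\delta\in\Xi\cap Q_+$. These are distinct on $\Xi$ by \eqref{nontriv}. Let $\langle w\rangle$ be the coefficient of the trivial character. Then $o_{ij}=\langle S_{ij}\rangle$, and
\[
\langle1\rangle=1,\qquad\langle f_lw\rangle=s_l\langle w\rangle+\sum_{w=w_1f_mw_2}c_{lm}K_m^+(|w_1|)\langle w_1w_2\rangle .
\]

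First let $c_{ii}=0$. The part of $\langle S_{ij}\rangle$ that involves only $s_i$ and $s_j$ is
\[
s_j\prod_{n=0}^{-a_{ij}}s_i(1-\chi q_i^{2n})=s_j\,p_{i,-a_{ij}}(\omega(\alpha_j,\alpha_i)).
\]
The numbers $c_{ij},c_{ji}$ vanish unless $d_i=d_j$, and so unless $a_{ij}\geq-1$. Their contributions to $\langle f_if_j\rangle$ and $\langle f_jf_i\rangle$ are $c_{ij}$ and $c_{ji}$. Their contributions to $\langle f_i^2f_j\rangle$, $\langle f_if_jf_i\rangle$ and $\langle f_jf_i^2\rangle$ are
\[
s_ic_{ij}(1+\chi),\qquad s_i(c_{ij}+c_{ji}),\qquad s_ic_{ji}(1+q_i^2).
\]
Substituting into $S_{ij}$ gives $r_{ij}$.

Now let $c_{ii}\ne0$. Then $c_{ij}=c_{ji}=0$, because $\tau$ is injective. If $s_j=0$, then $\langle S_{ij}\rangle=0$, as required. If $s_j\ne0$, then $\alpha_j$ and $2\alpha_i$ lie in $\Xi$, and $\omega(\alpha_i,\alpha_j)=\pm1$. Take $\lambda=4\alpha_j-2a_{ij}\alpha_i\in\Xi$. For this weight $K_i^\pm(\lambda)=1$ and $K_\beta^-(\lambda)=K_j^-(\lambda)\ne1$. The vector $f_iv_\lambda$ is singular and $\varphi_\lambda(f_iv_\lambda)=0$, so $\varphi_\lambda$ kills the submodule it generates. By Lemma \ref{rankone} applied to $v=f_jv_\lambda$,
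\[
\varphi_\lambda(S_{ij}v_\lambda)=\varphi_\lambda(f_i^{1-a_{ij}}f_jv_\lambda)=p_{i,-a_{ij}}(\omega(\alpha_j,\alpha_i))\,s_j(1-K_j^-(\lambda)).
\]
It remains to compare this with \eqref{oij}.
\end{proof}

\subsection{The main theorem}

\begin{definition}\label{admissible}
A spherical datum $\dd$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] $c_i=0$ whenever $\gamma_{\tau(i)}=\alpha_i+\alpha_k$ for some $k\in X$ with $a_{ik}=a_{ki}=-1$.
\item[(b)] $s_j\,p_{i,-a_{ij}}(\omega(\alpha_j,\alpha_i))+r_{ij}=0$ for all distinct $i,j\notin X$.
\item[(c)] The group $\Xi$ is generated by the set
\begin{equation}\label{monoid}
\{\lambda\in\Xi\cap P_+\mid p_{i,\lambda_i}(\omega(\alpha_i,\lambda))=0\text{ for all }i\in I\}.
\end{equation}
\end{itemize}
\end{definition}

A node $i$ with $s_i=c_{ii}=0$ imposes no condition in \eqref{monoid}.

\begin{theorem}\label{main}
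Let $G$ be a connected reductive group, and let $q$ be not a root of unity.

$(1)$ The map $\dd\mapsto\OO(\dd)$ is a bijection between equivalence classes of admissible spherical data and isomorphism classes of maximal quantum spherical varieties over $U_q\g$. The weight monoid of $\OO(\dd)$ is the set \eqref{monoid}.

$(2)$ Every quantum spherical variety embeds in a maximal one with the same lattice, and the latter is unique up to isomorphism. Two quantum spherical varieties are isomorphic if and only if they have the same weight monoid and equivalent data.
\end{theorem}

\begin{proof}
By Lemmas \ref{serre} and \ref{rankone} and Proposition \ref{ranktwo}, $\dd$ is admissible if and only if $\Gamma(\dd)$ generates $\Xi$. In that case $\Gamma(\dd)$ is the set \eqref{monoid}.

Let $A$ be a quantum spherical variety, and let $A\subset\OO(\dd)$ be the embedding of Theorem \ref{structure}. Then $\Gamma(\dd)$ contains the weight monoid of $A$, so $\dd$ is admissible. If $A$ is maximal, then $A=\OO(\dd)$.

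Conversely, let $\dd$ be admissible, and suppose that $\OO(\dd)\subset A'$, where $A'$ has lattice $\Xi$. By the uniqueness in Theorem \ref{structure}, the datum of $A'$ is equivalent to $\dd$. So $A'$ embeds in $\OO(\dd)$, and comparing multiplicities gives $A'=\OO(\dd)$. Thus $\OO(\dd)$ is maximal. The same uniqueness gives the injectivity in (1) and the uniqueness in (2). Finally, a submodule of $\OO(\dd)$ is determined by its set of highest weights.
\end{proof}

\section{Examples and applications}\label{examples}

We write $\varpi_i$ for the fundamental weights. An \emph{invariant ideal} is a two-sided ideal stable under $U_q\g$.

\subsection{First examples}

\begin{example}
Let $G=SL(2)$, so that $\omega=1$. If $\Xi=\Z\alpha$, then every pair $(c,s)$ is admissible, and the weight monoid is $2\Z_+\varpi$. The pair $(0,0)$ gives the quantum cone. The other equivalence classes form a projective line with coordinate $(c:s^2)$. These are the Podle\'s spheres, which include the algebras built from Verma modules in \cite[Section 5]{KMST}.

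If $\Xi=P$, then either $c=s=0$, which gives the quantum plane, or
\[
s^2(1-q^k)(1-q^{-k})+c(1-q^{-2})[k]^2=0
\]
for a unique odd $k>0$. In the second case the weight monoid consists of the even multiples of $\varpi$ and the odd multiples starting from $k\varpi$.
\end{example}

\begin{example}
Let $G=SL(n)$ and $\Xi=P$. The weights $\sigma_i=\alpha_i+\alpha_{i+1}$, $1\leq i\leq n-2$, are linearly independent, and
\[
(\alpha_i-\alpha_{i+1},\sigma_j)+(\alpha_j-\alpha_{j+1},\sigma_i)=0 .
\]
Hence there is an $\omega$ for which each $i\leq n-2$ is linked to $i+1$. Take $c_1=\dots=c_{n-2}=1$ and $c_{n-1}=0$, $s=0$. This datum is admissible, and $\OO(\dd)$ contains every simple module exactly once. Here $\tau$ is a shift, so non-involutive maps $\tau$ do occur.
\end{example}

\begin{corollary}\label{nogo}
Let $G/K$ be $Spin(7)/G_2$ or $Spin(9)/Spin(7)$. A quantum spherical variety with the multiplicities of $\C[G/K]$ satisfies $V(\lambda)V(\mu)=V(\lambda+\mu)$ for all $\lambda,\mu\in\Gamma$. In particular, unlike $\C[G/K]$, it has a proper nonzero invariant ideal.
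\end{corollary}

\begin{proof}
The weight monoids are $\Z_+\varpi_3$ in type $B_3$ and $\Z_+\varpi_1+\Z_+\varpi_4$ in type $B_4$ \cite{Kr}. So $X=\{1,2\}$ and $X=\{2,3\}$ respectively. No simple root is orthogonal to $X$, hence $s=0$. Linked nodes have equal lengths, so only $\tau(i)=i$ is possible. In the usual coordinates the weights $\alpha_i+\gamma_i$ are $\epsilon_1+\epsilon_3$ in type $B_3$, and $2\epsilon_1-\epsilon_2-\epsilon_4$, $\epsilon_2+\epsilon_4$ in type $B_4$. None of them is orthogonal to $X$. Thus $\Sigma$ is empty, and \eqref{tails} applies. The nontrivial submodules $V(\lambda)$ span an invariant ideal.
\end{proof}

\subsection{Example: the symmetric case}

Let $G$ be semisimple and simply connected, and let $G/K$ be an irreducible symmetric space with Satake diagram $(X,\tau_0)$. We assume that the scalar product is $\tau_0$-invariant, and we recall some facts from \cite{Ar,L3}. The map $\tau_0$ is a diagram automorphism with $\tau_0^2=1$ and $w_X\alpha_k=-\alpha_{\tau_0(k)}$ for $k\in X$. If $i\notin X$ is fixed by $\tau_0$, then $\alpha_i$ takes an integer value on the half-sum of the positive coroots of $X$.

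Let $I_0$ be the set of $\tau_0$-fixed nodes outside $X$ that have no neighbours in $X$. The highest weights of $\C[G/K]$ form a free monoid $\Gamma_K$. Its generators are $2\varpi_i$ for $i\in I_0$, $\varpi_i$ for the other $\tau_0$-fixed $i\notin X$, and $\varpi_i+\varpi_{\tau_0(i)}$ for the remaining $i\notin X$. Let $\Xi_K$ be the lattice they generate. It contains the weights $\alpha_i+\gamma_{\tau_0(i)}$, $i\notin X$.

Call a $\tau_0$-orbit in $I\setminus X$ \emph{special} in the following two cases: it is $\{i\}$ with $\alpha_i\in\Xi_K$; or it is $\{i,j\}$ with $i\ne j$, where $a_{ij}\ne0$ or $i$ has a neighbour in $X$. By inspection of the Satake diagrams, there is no special orbit if $K$ is semisimple, and there is exactly one otherwise.

For $\Xi=\Xi_K$ and $\omega=1$ we have $\tau=\tau_0$ on $I\setminus X$. When the $c_i$, $i\notin X$, are nonzero, the $b_i$ are Letzter's generators up to normalization and additive constants.

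\begin{theorem}\label{symmetric}
Let $A$ be a quantum spherical variety with weight monoid $\Gamma_K$ and without proper nonzero invariant ideals. Then $A$ is graded by the finite group $\Xi_K/\Z\Sigma$. Up to a twist by a $2$-cocycle of this group, $A$ is isomorphic to some $\OO(\Xi_K,1,c,s)$.

If $K$ is semisimple, one can take $s=0$ and $c_i=1$ for all $i\notin X$. Otherwise the equivalence class of $(c,s)$ is determined by one point of the projective line.
\end{theorem}

\begin{proof}
Let $\dd$ be the datum of $A$. Since $\Gamma_K=\Xi_K\cap P_+$, we have $A=\OO(\dd)$.

\emph{Step 1: if $s_i\ne0$, then $\omega(\alpha_i,\cdot)=1$ on $\Xi_K$.} Here $\alpha_i\in\Xi_K$, so $i\in I_0$. Every generator $\mu\ne2\varpi_i$ of $\Gamma_K$ has $\mu_i=0$, and \eqref{monoid} gives $\omega(\alpha_i,\mu)=1$. These generators and $\alpha_i$ together generate $\Xi_K$.

\emph{Step 2: if $c_i\ne0$, then $\tau(i)=\tau_0(i)$.} Put $j=\tau(i)$. The weight $\sigma_i\in\Xi_K$ is fixed by $\tau_0$. So if $j\ne\tau_0(i)$, then $i\ne j$ and both nodes are fixed by $\tau_0$. Suppose this is the case. Since $\sigma_i$ is orthogonal to $X$, we have $(\alpha_i,\alpha_k)=(\alpha_j,\alpha_k)$ for all $k\in X$.

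Assume first that $i$ and $j$ have no neighbours in $X$. Then $\sigma_i=\alpha_i+\alpha_j\in\Xi_K$, so $a_{ij}$ is even. As $d_i=d_j$, this gives $a_{ij}=0$. The vector $\alpha_i-\alpha_j$ is not orthogonal to $\Xi_K$, so by \eqref{link} the node $j$ is not linked to $i$. Condition (b) now reads $s_is_j(1-\omega(\alpha_j,\alpha_i))+c_i=0$. By Step 1 this gives $c_i=0$, a contradiction.

Now assume that $i$ and $j$ have neighbours in $X$. The diagram has no cycles, so they have exactly one, say $k$, and $k$ is fixed by $\tau_0$. The two edges have the same type, hence both are simple. If $\{k\}$ is a component of $X$, the integrality condition on $\alpha_i$ fails. Otherwise $k$ is the branch node of a simply laced diagram. It is then an end of a component of $X$ of type $A_m$ with $m\geq2$, and is not fixed by $-w_X$. Both cases are impossible.

\emph{Step 3: each $\tau_0$-orbit in $I\setminus X$ contains a node $i$ with $c_i\ne0$ or $s_i\ne0$.} Otherwise, by Step 2, some simple root $\alpha_i$ with $i\notin X$ occurs in no element of $\Sigma$. Dominant weights are nonnegative combinations of simple roots. By \eqref{tails}, the modules $V(\lambda)$ for which $\lambda$ has a positive coefficient at $\alpha_i$ span a proper nonzero invariant ideal.

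By Steps 2 and 3, $\Z\Sigma$ has finite index in $\Xi_K$. By \eqref{tails}, giving $V(\lambda)$ the degree $\lambda$ defines a grading of $A$ by $\Xi_K/\Z\Sigma$. Steps 1 and 2 and \eqref{link} show that $\omega$ descends to this group. Twisting by a suitable $2$-cocycle, we make $\omega=1$ without changing the invariant ideals. We may then apply Steps 1--3 to the twisted algebra.

On a non-special orbit $s$ vanishes. If such an orbit has two elements $i,j$, then (b) gives $c_i=c_j$. So each non-special orbit carries one nonzero parameter. A special orbit carries a nonzero pair, $(c_i,s_i)$ or $(c_i,c_j)$. The weight $\sigma_i$ depends only on the orbit of $i$, and the weights of different orbits are linearly independent. Hence equivalence normalizes the non-special parameters to $1$, and leaves only the ratio $(c_i:s_i^2)$ or $(c_i:c_j)$ on the special orbit.
\end{proof}

\begin{remark}
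In particular, when $K$ is semisimple and the group $\Xi_K/\Z\Sigma$ is cyclic, there is at most one algebra $A$ as in Theorem \ref{symmetric}. No dependence of $A$ on $q$, no $*$-structure, and no embedding in $\C[G]_q$ is assumed.
\end{remark}

\end{document}
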